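# A Lefschetz Principle for Rational Curves on Calabi–Yau Complete Intersections

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a topological counterpart of the genus-zero mirror principle. Let $X$ be a Calabi–Yau $n$-fold cut out by ample divisors in a homogeneous space $G/P$. In every curve class, the space of irreducible rational curves on $X$ has the compactly supported rational cohomology of the corresponding space for $G/P$ in degrees below $n-3$. The same holds for the Chow variety of rational cycles. The bound is optimal, and $X$ need be neither general nor smooth. It follows that for $n\ge4$ every rational curve on $X$ is algebraically equivalent to a sum of lines, in contrast with Clemens' theorem for the quintic threefold. Using a cohomological multiple cover formula, we also show that every $n$-dimensional Calabi–Yau complete intersection in projective space, $n\ge 3$, contains an irreducible rational curve of degree $2^{\lfloor (n-3)/5\rfloor}$.

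## 1. Introduction

Let $X$ be a complex projective Calabi–Yau manifold of dimension $n$. The moduli space $\overline M_{0,0}(X,\beta)$ of stable maps has virtual dimension $n-3$ for every curve class $\beta$. For complete intersections in projective space, the resulting Gromov–Witten invariants with hyperplane insertions are known. The mirror theorem of Givental [Gi] and Lian–Liu–Yau [LLY] was extended to two marked points by Zinger [Z1] and Cherveny [Ch], and later to any number of marked points [Z2].

These invariants are meant to count irreducible rational curves, once multiple covers are removed by the Aspinwall–Morrison formula [AM], [KlP]. They are virtual, however, and say little about the curves lying on a given $X$. A nonzero count in degree $d$ does not even produce an irreducible curve of degree $d$, since it may be carried entirely by reducible curves and multiple covers.

This paper concerns the actual spaces of curves. Let $R_\beta(X)$ be the space of irreducible reduced rational curves of class $\beta$ in $X$, possibly singular. Let $C_\beta(X)$ be the Chow variety of effective $1$-cycles of class $\beta$ whose components are all rational. Suppose that $X$ is cut out by ample divisors in $Y=G/P$. We prove that for every $\beta$ the restriction maps

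$$
H^i_c(R_\beta(Y),\mathbb Q)\to H^i_c(R_\beta(X),\mathbb Q),\qquad
H^i(C_\beta(Y),\mathbb Q)\to H^i(C_\beta(X),\mathbb Q) \tag{1}
$$

are bijective for $i<n-3$ and injective for $i=n-3$ (Theorems 5.1 and 5.2). This is the range one would expect for an intersection of ample divisors of the virtual dimension. We make no assumption on the true dimension of these spaces, which on a general quintic threefold is the subject of Clemens' conjecture.

There are two main consequences.

* If $n\ge4$, every rational curve on $X$ is algebraically equivalent to a sum of lines, and rational curves contribute nothing to the Griffiths group (Theorem 6.1). On a very general quintic threefold they generate a subgroup of infinite rank [Cl].
* If $Y$ is a projective space, $d=p_1\cdots p_k$ is a product of primes, and $n-3\ge\sum(4p_j-3)$, then $X$ contains an irreducible rational curve of degree $d$ (Theorem 6.2). In particular it contains one of degree $2^{\lfloor(n-3)/5\rfloor}$.

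Both hold for every $X$, and both have versions for complete intersections of general type.

The closest earlier results are the following. Debarre and Manivel [DM] proved a Lefschetz theorem for the scheme of linear spaces in a complete intersection, when that scheme is smooth of the expected dimension. This gives (1) for lines on a general $X\subset\mathbb P^r$. Tian and Zong [TZ, Theorem 6.2] proved that rational curves on a Fano complete intersection of index at least two in $\mathbb P^r$ are algebraically equivalent to sums of lines. They apply Hartshorne's connectedness theorem to the linear model, and the idea of using its topology in this way is theirs. Their argument needs the constant maps to form a small subset of that model. In the Calabi–Yau case the constant maps exceed its expected dimension.

Rational curves of higher degree on *general* Calabi–Yau hypersurfaces have been constructed by deformation from special ones [Cl], [Ka], [Ra]. Such curves may break under specialization, so a statement about *every* member of a family is a different problem. For projective K3 surfaces, the existence of infinitely many rational curves on every member was completed in [CGL]. We know of no earlier result in higher dimension giving irreducible curves other than lines on every member. We do not obtain curves of unbounded degree on a fixed $X$, and Section 6.4 explains why our method cannot.

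The proof follows the plan of the mirror principle. On the linear model of [LLY], the condition that a curve lie in $X$ is given by ample divisors. This is why the Euler data there are products of linear factors, and it also gives a Lefschetz theorem. Two corrections are needed to reach honest curves. Section 3 removes the base points, which in the numerical theory produce the mirror transformation. Section 4 removes the multiple covers and computes the cohomology that they create. Section 5 proves the Lefschetz theorems, and Section 6 gives the applications.

The stratification by base points goes back to Segal [Se]. Similar inductions on compactly supported cohomology appear in [FW] and [Che].

## 2. Preliminaries

### 2.1. Cohomology with Compact Supports

All varieties are complex, separated and possibly reducible, and carry the classical topology. Coefficients are rational. Let $\mathcal K$ be a bounded constructible complex on a variety $Z$.

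**Definition.** The pair $(Z,\mathcal K)$ *vanishes through degree $b$* if $H^i_c(Z,\mathcal K)=0$ for all $i\le b$. We omit $\mathcal K$ when it is the constant sheaf.

We will use four standard facts.

**(A)** If $Z$ has a finite filtration by closed subsets whose successive differences vanish through degree $b$, then so does $Z$. If $Z$ and a closed subset $Z'$ vanish through degree $b$, then so does $Z\setminus Z'$. Both statements hold for any $\mathcal K$, by the exact sequence

$$
\cdots\to H^{i-1}_c(Z',\mathcal K)\to H^i_c(Z\setminus Z',\mathcal K)\to H^i_c(Z,\mathcal K)\to H^i_c(Z',\mathcal K)\to\cdots. \tag{2}
$$

**(B)** If every fiber of a morphism $Z\to B$, with the restriction of $\mathcal K$, vanishes through degree $b$, then so does $(Z,\mathcal K)$. This follows from base change and the Leray spectral sequence with compact supports.

**(C)** Suppose that $Z$ vanishes through degree $b$, and that the cohomology sheaves of $\mathcal K$ are constant and lie in nonnegative degrees. Then $(Z,\mathcal K)$ vanishes through degree $b$, by the hypercohomology spectral sequence.

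**(D)** Let $Z\to B$ be a principal $PGL_2$-bundle. If $H^a_c(B)$ is the lowest nonzero group of $B$, then the lowest nonzero group of $Z$ is $H_c^{a+3}(Z)\cong H^a_c(B)$. Indeed, $PGL_2(\mathbb C)$ is connected and homeomorphic to $\mathbb{RP}^3\times\mathbb R^3$. Its compactly supported cohomology is therefore $\mathbb Q$ in degrees $3$ and $6$ and zero otherwise, and the Leray spectral sequence gives the claim.

Positivity enters through the following lemma.

**Lemma 2.1.** *If $U$ is covered by $m\ge1$ affine open sets and $\mathcal P$ is a perverse sheaf on $U$, then $H^i_c(U,\mathcal P)=0$ for $i\le -m$.*

*Proof.* The case $m=1$ is Artin's vanishing theorem [BBD, §4.1]. In general write $U=U_1\cup U'$, with $U_1$ affine and $U'$ covered by $m-1$ affine open sets. Then $U_1\cap U'$ is also covered by $m-1$ affine open sets. The lemma follows by induction from the exact sequence

$$
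H^i_c(U_1,\mathcal P)\oplus H^i_c(U',\mathcal P)\to H^i_c(U,\mathcal P)\to H^{i+1}_c(U_1\cap U',\mathcal P).\qquad\blacksquare
$$

### 2.2. Complete Intersections in $G/P$

Let $Y=G/P$, with $G$ semisimple and simply connected and $P$ parabolic. The nef generators $H_1,\dots,H_\rho$ of $\operatorname{Pic}Y$ embed $Y$ in a product $\prod_i\mathbb P(V_i)$. An effective curve class is a vector $\beta=(\beta_1,\dots,\beta_\rho)$ of nonnegative integers $\beta_i=H_i\cdot\beta$. We order classes componentwise and put $|\beta|=\sum\beta_i$.

A *line* is a curve with $|\beta|=1$. Lines of each of the $\rho$ classes pass through every point. Hence each nonzero effective class is represented by a chain of lines starting at any given point.

We use coarse moduli spaces of stable maps. For a homogeneous target, $\overline M_{0,k}(Y,\beta)$ is projective of the expected dimension and has finite quotient singularities [FP]. It is also irreducible [Th], [KiP].

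Fix ample line bundles $L_1,\dots,L_s$ on $Y$, with $s\geq1$, and **arbitrary** sections $F_j\in H^0(Y,L_j)$. Let $X$ be their common zero set. By the Borel–Weil theorem, each $F_j$ is the restriction of a multihomogeneous polynomial, of positive degree in every $V_i$. Define

$$
n=\dim Y-s,\qquad \iota(\beta)=-\Big(K_Y+\sum_j L_j\Big)\cdot\beta,\qquad
v(\beta)=n+\min_{0\le\beta'\le\beta}\iota(\beta').
$$

Note that $v(\beta')\ge v(\beta)$ when $\beta'\le\beta$. We say that $X$ is *of Calabi–Yau type* if $\sum L_j=-K_Y$. In that case $v(\beta)=n$ for all $\beta$.

Let $\operatorname{Map}_\beta(Y)$ be the smooth variety of morphisms $\mathbb P^1\to Y$ of class $\beta$. For $\beta\ne0$, let $\operatorname{Bir}_\beta(Y)$ be the subset of maps that are birational onto their images. It is open, and it is a principal $PGL_2$-bundle over an open subset $R_\beta(Y)$ of $\overline M_{0,0}(Y,\beta)$.

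Each space of curves in $Y$ has a closed subset of curves lying in $X$. A circle will denote the complement, so that for example

$$
\operatorname{Map}^\circ_\beta=\operatorname{Map}_\beta(Y)\setminus\operatorname{Map}_\beta(X),\qquad R^\circ_\beta=R_\beta(Y)\setminus R_\beta(X).
$$

By (2), a Lefschetz theorem is a vanishing theorem for such a complement.

### 2.3. The Linear and Nonlinear Models

Let $S_d$ be the space of binary forms of degree $d$. The *linear model* is

$$
N_\beta=\prod_i\mathbb P(V_i\otimes S_{\beta_i}).
$$

Extracting greatest common divisors writes each $x\in N_\beta$ uniquely as $x=g\cdot f$. Here $g$ lies in $\mathbb P^\gamma:=\prod_i\mathbb P(S_{\gamma_i})$ for some $0\le\gamma\le\beta$, and $f$ is a morphism $\mathbb P^1\to\prod\mathbb P(V_i)$ of class $\beta-\gamma$. The zeros of the components of $g$ are the *base points* of $x$.

Let $Q_\beta(Y)$ and $Q_\beta(X)$ be the closed subsets of $N_\beta$ on which $f$ maps into $Y$ and into $X$. Inside $Q_\beta(Y)$, the set $Q_\beta(X)$ is defined by the vanishing of the coefficients of the binary forms $F_j(x)\in S_{L_j\cdot\beta}$. These coefficients are

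$$
m_\beta=\sum_j(L_j\cdot\beta+1) \tag{3}
$$

sections of ample line bundles on $N_\beta$.

The *nonlinear model* is $M_\beta=\overline M_{0,0}(Y\times\mathbb P^1,(\beta,1))$. It is irreducible of dimension

$$
D_\beta=\dim Y-K_Y\cdot\beta.
$$

A point of $M_\beta$ consists of a map $f:\mathbb P^1\to Y$, distinct points $z_1,\dots,z_k\in\mathbb P^1$, and one-pointed stable maps to $Y$ of nonzero classes $\gamma^1,\dots,\gamma^k$ attached at these points.

The collapsing morphism of [Gi], [LLY], applied to each factor $\mathbb P(V_i)$, gives

$$
\varphi:M_\beta\to Q_\beta(Y).
$$

It sends the point just described to $g\cdot f$, where $g_i$ has divisor $\sum_a\gamma^a_i z_a$. It is surjective, because chains of lines can be attached anywhere, and it is an isomorphism over $\operatorname{Map}_\beta(Y)$. Hence $Q_\beta(Y)$ is irreducible of dimension $D_\beta$. Finally,

$$
D_\beta-m_\beta=n+\iota(\beta)\ge v(\beta). \tag{4}
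$$

## 3. Base Points

When $Y$ is a projective space, $Q_\beta(Y)=N_\beta$ is smooth. In general it is singular, so we replace its constant sheaf by the shifted intersection complex

$$
\mathcal I_\beta=IC_{Q_\beta(Y)}[-D_\beta].
$$

This restricts to the constant sheaf on $\operatorname{Map}_\beta(Y)$. Intersection complexes of this kind are studied in detail in [BFGM]. We need only the following weak statement.

**Lemma 3.1.** *Fix $0\le\gamma\le\beta$ and $g\in\mathbb P^\gamma$. On the slice $g\cdot\operatorname{Map}_{\beta-\gamma}(Y)$, the cohomology sheaves of $\mathcal I_\beta$ are constant and lie in nonnegative degrees.*

*Proof.* The map $\varphi$ is proper and birational, and $M_\beta$ has finite quotient singularities. By the decomposition theorem [BBD, Théorème 6.2.5], $\mathcal I_\beta$ is a direct summand of $R\varphi_*\mathbb Q$. The slice is connected, so a direct summand of a constant sheaf on it is constant. It therefore suffices to show that each $R^q\varphi_*\mathbb Q$ is constant on the slice.

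The element $g$ determines the points $z_1,\dots,z_k$ and the classes $\gamma^1,\dots,\gamma^k$. Gluing gives a bijective morphism

$$
\operatorname{Map}_{\beta-\gamma}(Y)\times_{Y^k}\prod_{a=1}^k\overline M_{0,1}(Y,\gamma^a)\longrightarrow\varphi^{-1}\big(g\cdot\operatorname{Map}_{\beta-\gamma}(Y)\big),
$$

where $\operatorname{Map}_{\beta-\gamma}(Y)$ maps to $Y^k$ by evaluation at the $z_a$. Both sides are proper over the slice, so this is a homeomorphism.

The evaluation map $\prod_a\overline M_{0,1}(Y,\gamma^a)\to Y^k$ is $G^k$-equivariant, hence a fiber bundle. Since $Y^k$ is simply connected, the higher direct images of $\mathbb Q$ under it are constant. By proper base change, they pull back to the restrictions of the sheaves $R^q\varphi_*\mathbb Q$. $\blacksquare$

**Lemma 3.2 (Base Point Lemma).** *For every $\beta\ge0$, the space $\operatorname{Map}^\circ_\beta$ vanishes through degree $v(\beta)$.*

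*Proof.* We use induction on $|\beta|$. By (3), the variety $Q^\circ_\beta=Q_\beta(Y)\setminus Q_\beta(X)$ is covered by $m_\beta$ affine open sets. Lemma 2.1 and (4) show that $(Q^\circ_\beta,\mathcal I_\beta)$ vanishes through degree $v(\beta)$. This settles the case $\beta=0$.

By (A), it remains to prove the same vanishing for $(B,\mathcal I_\beta)$, where

$$
B=Q^\circ_\beta\setminus\operatorname{Map}^\circ_\beta
$$

is the closed subset of elements with base points.

The multiplication maps $N_{\beta-\gamma}\times\mathbb P^\gamma\to N_\beta$ are proper. It follows that $B$ has a finite filtration by closed subsets whose successive differences are the loci $B_\gamma$, for $0\ne\gamma\le\beta$, on which the common divisor has degree exactly $\gamma$. Moreover, multiplication restricts to a proper bijection, and so to a homeomorphism,

$$
\operatorname{Map}^\circ_{\beta-\gamma}\times\mathbb P^\gamma\longrightarrow B_\gamma .
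$$

By induction, each fiber of the projection to $\mathbb P^\gamma$ vanishes through degree $v(\beta-\gamma)\ge v(\beta)$. By Lemma 3.1 and (C), this remains true with coefficients in $\mathcal I_\beta$. Now (B) gives the vanishing for $(B_\gamma,\mathcal I_\beta)$, and (A) gives it for $(B,\mathcal I_\beta)$. $\blacksquare$

**Remark.** The strata of $Q_\beta(X)$ can be far larger than expected. For a Calabi–Yau $n$-fold in projective space, $Q_d(X)$ has expected dimension $n$ but contains $X\times\mathbb P^d$. The proof never uses the dimensions of these strata. It uses only that each is built from the same problem in a smaller degree.

## 4. Multiple Covers

### 4.1. A Covering Lemma

A nonconstant map $h:\mathbb P^1\to Y$ of class $\beta$ factors through the normalization of its image as $h=f\circ u$. Here $u:\mathbb P^1\to\mathbb P^1$ has some degree $k$, and $f\in\operatorname{Bir}_{\beta/k}(Y)$. The factorization is unique up to $PGL_2$, and we call $k$ the *covering degree* of $h$.

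Let $T_{\beta,k}(Y)$ be the set of maps of covering degree $k$. Let $\mathcal H_k\subset Gr(2,S_k)$ be the open set of pencils without base points.

**Lemma 4.1 (Covering Lemma).** *The maps of covering degree at least $k$ form a closed subset of $\operatorname{Map}_\beta(Y)$. If $k$ divides $\beta$, then $T_{\beta,k}(Y)$ is homeomorphic to a fiber bundle over $\mathcal H_k$ with fiber $\operatorname{Bir}_{\beta/k}(Y)$ and structure group $PGL_2$. The subset $T^\circ_{\beta,k}$ corresponds to the subbundle with fiber $\operatorname{Bir}^\circ_{\beta/k}$.*

*Proof.* Suppose that $k$ divides $\beta$. Let $E_k\to Gr(2,S_k)$ be the bundle whose fiber at a pencil $W$ is

$$
\prod_i\mathbb P(V_i\otimes\operatorname{Sym}^{\beta_i/k}W).
$$

A nonzero binary form in a basis of $W$ is a product of nonzero elements of $W$. Hence multiplication $\operatorname{Sym}^eW\to S_{ek}$ is injective, and substitution defines a morphism of projective varieties $E_k\to N_\beta$.

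The image of a point $(W,f)$ has no base points exactly when neither $W$ nor $f$ has any. So the preimage $E_k'$ of $\operatorname{Map}_\beta(Y)$ is a bundle over $\mathcal H_k$ with fiber $\operatorname{Map}_{\beta/k}(Y)$, and the map $E'_k\to\operatorname{Map}_\beta(Y)$ is proper. Its image contains $T_{\beta,k}(Y)$ and consists of maps of covering degree at least $k$. For any given lower bound, the union of these images over all divisors of $\beta$ meeting that bound proves the first assertion.

The preimage of $T_{\beta,k}(Y)$ in $E'_k$ is the subbundle on which $f$ is birational. It maps properly to $T_{\beta,k}(Y)$, and bijectively by uniqueness of the factorization. This is the required homeomorphism. The last assertion holds because $h$ and $f$ have the same image. $\blacksquare$

**Lemma 4.2.** *For every $\beta\ne0$, the space $\operatorname{Bir}^\circ_\beta$ vanishes through degree $v(\beta)$, and $R^\circ_\beta$ vanishes through degree $v(\beta)-3$.*

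*Proof.* We use induction on $|\beta|$. Let $k\ge2$ divide $\beta$. By Lemma 4.1, the inductive hypothesis and (B), the stratum $T^\circ_{\beta,k}$ vanishes through degree $v(\beta/k)\ge v(\beta)$. By (A), the union of these strata vanishes through degree $v(\beta)$.

This union is closed in $\operatorname{Map}^\circ_\beta$, with complement $\operatorname{Bir}^\circ_\beta$. The first claim now follows from Lemma 3.2 and (A). The second follows from (D). $\blacksquare$

### 4.2. A Cohomological Multiple Cover Formula

In this subsection $Y=\mathbb P^r$. We show that the lowest compactly supported cohomology of $R_d(\mathbb P^r)$ comes entirely from iterated covers of lines.

For $d=p_1\cdots p_k$, with the primes repeated according to multiplicity, put

$$
w(d)=\sum_{j=1}^k(4p_j-3).
$$

Let $\nu(d)$ be the number of distinct orderings of $p_1,\dots,p_k$. Thus $w(1)=0$ and $\nu(1)=1$, and

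$$
w(ab)=w(a)+w(b),\qquad \nu(d)=\sum_{p\mid d,\ p\text{ prime}}\nu(d/p)\quad(d\ge2).
$$

Since $a+b\le ab$ for $a,b\ge2$, induction gives

$$
w(d)\le4d-3\ \text{ for all }d,\qquad w(d)\le 4d-6\ \text{ for composite }d. \tag{5}
$$

We use the following known result ([Se], [CCMM]; see also [FW]). For $d,r\ge1$, the space of holomorphic maps $\mathbb P^1\to\mathbb P^r$ of degree $d$ sending $\infty$ to a given point has the rational cohomology of the sphere $S^{2r-1}$.

**Lemma 4.3.** *We have $H^i_c(\operatorname{Map}_d(\mathbb P^r))=0$ for $i<2(r+1)(d-1)+3$. The group $H^i_c(\mathcal H_k)$ is $\mathbb Q$ for $i=4k-4$ and zero otherwise.*

*Proof.* Evaluation at $\infty$ is a fiber bundle $\operatorname{Map}_d(\mathbb P^r)\to\mathbb P^r$. By the quoted result, $\operatorname{Map}_d(\mathbb P^r)$ has no cohomology above degree $4r-1$. It is a complex manifold of dimension $(r+1)(d+1)-1$, so Poincaré duality gives the first claim.

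The space $\operatorname{Map}_k(\mathbb P^1)$ is a principal $PGL_2$-bundle over $\mathcal H_k$. By the first claim and (D), $H^i_c(\mathcal H_k)=0$ for $i<4k-4$. The second claim follows, because $\mathcal H_k$ is a connected complex manifold of dimension $2k-2$. $\blacksquare$

**Theorem 4.4 (Multiple Cover Formula).** *Let $r\ge3$ and $d\ge1$. Then $H^i_c(R_d(\mathbb P^r))=0$ for $i<w(d)$, and*

$$
\dim H^{w(d)}_c(R_d(\mathbb P^r))=\nu(d).
$$

*Proof.* We drop $\mathbb P^r$ from the notation. By (D), it suffices to prove the following statement, which we do by induction on $d$:

$$
\text{for } i\le w(d)+4,\qquad
\dim H^i_c(\operatorname{Bir}_d)=\begin{cases}\nu(d)& \text{if } i=w(d)+3,\\ 0&\text{otherwise.}\end{cases} \tag{6}
$$

The space $\operatorname{Bir}_1$ is a principal $PGL_2$-bundle over the Grassmannian of lines, which is compact and connected and has $H^1=0$. This proves (6) for $d=1$.

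Let $d\ge2$, and let $T\subset\operatorname{Map}_d$ be the closed subset of multiple covers. By (5),

$$
w(d)+4\le4d+1<8(d-1)+3\le 2(r+1)(d-1)+3 .
$$

Lemma 4.3 and the sequence (2) therefore give

$$
H^i_c(\operatorname{Bir}_d)\cong H^{i-1}_c(T)\qquad\text{for }i\le w(d)+4. \tag{7}
$$

The set $T$ is stratified by the $T_{d,k}$ with $k\mid d$ and $k\ge2$. The structure group in Lemma 4.1 is connected, so the Leray spectral sequence over $\mathcal H_k$ has constant coefficients. By Lemma 4.3 it has a single column, and

$$
H^j_c(T_{d,k})\cong H_c^{\,j-4k+4}(\operatorname{Bir}_{d/k}).
$$

By induction, the lowest nonzero group of $T_{d,k}$ has dimension $\nu(d/k)$ and lies in degree

$$
w(d/k)+4k-1=w(d)+2+\big(4k-3-w(k)\big).
$$

The group in the next degree is zero. The displayed degree equals $w(d)+2$ when $k$ is prime. By (5), it is at least $w(d)+5$ when $k$ is composite.

Now consider the spectral sequence of the filtration of $T$ by covering degree. In total degrees at most $w(d)+3$, its first page is concentrated in total degree $w(d)+2$. No nonzero differential can enter or leave that degree. So in this range $H^j_c(T)$ is zero unless $j=w(d)+2$, where its dimension is $\sum_{p\mid d}\nu(d/p)=\nu(d)$. Together with (7), this proves (6). $\blacksquare$

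## 5. Lefschetz Theorems

We return to $X\subset Y=G/P$ as in Section 2.2. Recall that $v(\beta)=n$ when $X$ is of Calabi–Yau type.

### 5.1. Irreducible Curves

**Theorem 5.1 (Lefschetz Theorem I).** *For every nonzero effective class $\beta$, the restriction map*

$$
H^i_c(R_\beta(Y))\to H^i_c(R_\beta(X))
$$

*is bijective for $i<v(\beta)-3$ and injective for $i=v(\beta)-3$.*

*Proof.* Apply Lemma 4.2 and the sequence (2) to the closed subset $R_\beta(X)\subset R_\beta(Y)$. $\blacksquare$

### 5.2. Chow Varieties

Let $C_\beta(Y)$ be the subset of the Chow variety of $Y$ consisting of effective $1$-cycles of class $\beta$ with rational components. The cycles need not be connected.

For each unordered decomposition $\tau=(\beta^1,\dots,\beta^k)$ of $\beta$ into nonzero effective classes, taking images with multiplicity and adding them gives a morphism

$$
\sigma_\tau:\prod_{a=1}^k\overline M_{0,0}(Y,\beta^a)\longrightarrow C_\beta(Y).
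$$

The images of the $\sigma_\tau$ cover $C_\beta(Y)$, which is therefore projective. So is its closed subset $C_\beta(X)$.

**Theorem 5.2 (Lefschetz Theorem II).** *For every nonzero effective class $\beta$, the restriction map*

$$
H^i(C_\beta(Y))\to H^i(C_\beta(X))
$$

*is bijective for $i<v(\beta)-3$ and injective for $i=v(\beta)-3$.*

*Proof.* We must show that $C^\circ_\beta$ vanishes through degree $v(\beta)-3$.

Count the components of a cycle with multiplicity. The cycles with at least $k$ components form a closed set, namely the union of the images of the $\sigma_\tau$ with $\tau$ of length at least $k$. Let $C^{(k)}$ be the set of cycles with exactly $k$ components. It is the disjoint union of the sets $C_\tau$ of cycles whose components have the classes listed in $\tau$, for $\tau$ of length $k$.

An unmarked genus-zero stable map with only one noncontracted component has an irreducible domain. Hence

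$$
\sigma_\tau^{-1}(C^{(k)})=\prod_a R_{\beta^a}(Y).
$$

This product maps properly to $C^{(k)}$, with image $C_\tau$. It follows that each $C_\tau$ is closed in $C^{(k)}$, and hence also open. It also follows that there is a homeomorphism

$$
C_\tau\cong\Big(\prod_a R_{\beta^a}(Y)\Big)\Big/\Gamma_\tau, \tag{8}
$$

where $\Gamma_\tau$ is the finite group permuting factors of equal class.

Under (8), $C^\circ_\tau$ is the quotient of $\prod_aR_{\beta^a}(Y)\setminus\prod_aR_{\beta^a}(X)$. Stratify this difference by the first curve that does not lie in $X$. The strata are

$$
\prod_{a<b}R_{\beta^a}(X)\times R^\circ_{\beta^b}\times\prod_{a>b}R_{\beta^a}(Y),\qquad 1\le b\le k.
$$

By Lemma 4.2 and (B), the $b$-th stratum vanishes through degree $v(\beta^b)-3\ge v(\beta)-3$. By (A), the difference vanishes through degree $v(\beta)-3$. Taking $\Gamma_\tau$-invariants gives the same for $C^\circ_\tau$, and a second use of (A) gives it for $C^\circ_\beta$. $\blacksquare$

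## 6. Applications

### 6.1. Degeneration to Lines

**Theorem 6.1.** *Suppose that $v(\beta)\ge4$. This holds for all $\beta$ if $X$ is of Calabi–Yau type and $n\ge4$.*

1. *The variety $C_\beta(X)$ is nonempty and connected.*
2. *Every cycle in $C_\beta(X)$ is algebraically equivalent on $X$ to $\sum_i\beta_i\ell_i$, where $\ell_i$ is any line of the $i$-th class in $X$. Such lines exist whenever $\beta_i>0$.*
3. *If $|\beta|\ge2$, the closure in $C_\beta(X)$ of every connected component of $R_\beta(X)$ contains a reducible or nonreduced cycle.*

*In particular, let $X$ be a smooth Calabi–Yau complete intersection of ample divisors in $G/P$, of dimension at least four. Then every homologically trivial integral combination of rational curves on $X$ is algebraically equivalent to zero.*

*Proof.* The image of each $\sigma_\tau$ is connected and contains a sum of lines. All sums of lines of class $\beta$ lie in the image of a single $\sigma_\tau$. So $C_\beta(Y)$ is connected, and Theorem 5.2 with $i=0$ proves the first statement.

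The first statement also applies to each line class $\beta'\le\beta$, which gives the lines $\ell_i$. The second statement follows, because cycles in a connected closed subset of the Chow variety of $X$ are algebraically equivalent.

If $|\beta|\ge2$, then $R_\beta(Y)$ is an open subset of the irreducible variety $\overline M_{0,0}(Y,\beta)$ that omits the chains of lines. Hence $H^0_c(R_\beta(Y))=0$. By Theorem 5.1, $H^0_c(R_\beta(X))=0$, so no connected component of $R_\beta(X)$ is compact. This proves the third statement.

Finally, an integral combination $Z$ of rational curves is algebraically equivalent to $\sum_i(H_i\cdot Z)\ell_i$. This is zero when $Z$ is homologically trivial. $\blacksquare$

**Example.** The theorem applies to every sextic fourfold in $\mathbb P^5$, every fourfold linear section of $Gr(2,8)$, and every hypersurface of degree $(2,2,2,2,2)$ in $(\mathbb P^1)^5$. Rational curves on these varieties are expected to move in families of dimension one. The third statement breaks them although they need not move with any point fixed, as bend-and-break would require.

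**Example.** The total space of a pencil of quintic threefolds is a hypersurface of degree $(5,1)$ in $\mathbb P^4\times\mathbb P^1$, and $v(\beta)=4$ for $\beta=(d,0)$. So every irreducible rational curve of degree $d\ge2$ on a quintic threefold can be deformed to a reducible or nonreduced cycle within any pencil containing that quintic.

### 6.2. Irreducible Curves of Exponential Degree

Let $X\subset\mathbb P^r$ be defined by arbitrary forms of positive degrees $l_1,\dots,l_s$, with $\sum l_j\ge r+1$. Then $n=r-s$, and

$$
v(d)-3=n-3+\Big(r+1-\sum_j l_j\Big)d
$$

is the expected dimension of $R_d(X)$.

**Theorem 6.2.** *If the expected dimension of $R_d(X)$ is at least $w(d)$, then*

$$
\dim H^{w(d)}_c(R_d(X))\ge\nu(d)>0,
$$

*and $X$ contains an irreducible rational curve of degree exactly $d$.*

*In particular, every Calabi–Yau complete intersection of dimension $n\ge3$ in projective space, smooth or not, contains irreducible rational curves of degree $2^k$ for all $0\le k\le(n-3)/5$, and of every degree $d\le n/4$.*

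*Proof.* The hypothesis forces $r>n\ge3$, so Theorem 4.4 applies. By Theorem 5.1, the $\nu(d)$-dimensional group $H^{w(d)}_c(R_d(\mathbb P^r))$ injects into $H^{w(d)}_c(R_d(X))$. A space with nonzero cohomology is nonempty.

In the Calabi–Yau case the expected dimension is $n-3$. The last assertion then follows from $w(2^k)=5k$ and $w(d)\le4d-3$. $\blacksquare$

The table gives the dimension from which the theorem guarantees a curve of degree $d$ on every Calabi–Yau complete intersection.

| $d$ | 2 | 3 | 4 | 5 | 6 | 8 | 12 | 16 | 1024 |
|---|---|---|---|---|---|---|---|---|---|
| $w(d)$ | 5 | 9 | 10 | 17 | 14 | 15 | 19 | 20 | 50 |
| $\nu(d)$ | 1 | 1 | 1 | 1 | 2 | 1 | 3 | 1 | 1 |
| $n\ge$ | 8 | 12 | 13 | 20 | 17 | 18 | 22 | 23 | 53 |

**Example.** Every hypersurface of degree $l\ge r+1$ in $\mathbb P^r$ with $3r-2l-2\ge5$ contains a smooth conic. This is within a constant of the best possible bound, since a general hypersurface with $3r-2l-2<0$ contains none [Fu].

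### 6.3. The First Betti Numbers

**Lemma 6.3.** *Let $X\subset\mathbb P^r$ be of Calabi–Yau type with $n\ge6$. Then for every $d\ge1$,*

$$
H^0(C_d(X))=\mathbb Q,\qquad H^1(C_d(X))=0,\qquad H^2(C_d(X))=\mathbb Q.
$$

*Proof.* By (8), the sums of lines form a closed subset of $C_d(\mathbb P^r)$ homeomorphic to $\operatorname{Sym}^dGr(2,r+1)$. Every other stratum involves a factor $R_e(\mathbb P^r)$ with $e\ge2$. Since $w(e)\ge5$, such a stratum vanishes through degree $4$, by Theorem 4.4 and (B).

So $C_d(\mathbb P^r)$ has the cohomology of $\operatorname{Sym}^dGr(2,r+1)$ in degrees at most $3$. The first three Betti numbers of that space are $1,0,1$. Now apply Theorem 5.2. $\blacksquare$

### 6.4. Sharpness

**The range in (1) is optimal for every $n\ge3$.** Let $X\subset\mathbb P^{n+1}$ be a general hypersurface of degree $n+2$. Its variety of lines is smooth of dimension $n-3$, with canonical bundle $\mathcal O\big(\binom{n+3}{2}-n-2\big)$ [DM]. For $n\ge4$ it therefore carries a nonzero holomorphic $(n-3)$-form, whose class cannot come from the Grassmannian. For $n=3$ it consists of $2875$ points. In either case (1) is not surjective in degree $n-3$. Likewise, the condition $n\ge4$ in Theorem 6.1 cannot be dropped, by [Cl].

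**The Chow variety cannot be replaced by the space of stable maps.** Let $X\subset\mathbb P^5$ be a general sextic. Planar double lines form a family of dimension $11$, and each imposes $13$ conditions on sextics, so $X$ contains none. Hence no double cover of a line is a limit of reduced conics in $\overline M_{0,0}(X,2)$. The double covers thus form an open and closed subset. Since $X$ contains both lines and smooth conics [DM], [Fu], the space $\overline M_{0,0}(X,2)$ is disconnected, although $C_2(X)$ is connected.

**The degrees reached on a fixed $X$ are bounded.** We have $w(d)\ge5\log_2d$. So when $d>2^{(n-3)/5}$, Theorem 4.4 shows that $H^i_c(R_d(\mathbb P^r))$ is zero for all $i\le n-3$. Theorems 5.1, 5.2 and 6.1 still hold in these degrees, but the injectivity in Theorem 5.1 no longer detects any curve. Whether every smooth Calabi–Yau complete intersection of dimension at least three contains irreducible rational curves of arbitrarily large degree is not settled here.

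## References

[AM] P. Aspinwall and D. Morrison, *Topological field theory and rational curves*, Comm. Math. Phys. 151 (1993).

[BBD] A. Beilinson, J. Bernstein and P. Deligne, *Faisceaux pervers*, Astérisque 100 (1982).

[BFGM] A. Braverman, M. Finkelberg, D. Gaitsgory and I. Mirković, *Intersection cohomology of Drinfeld's compactifications*, Selecta Math. 8 (2002).

[CCMM] F. Cohen, R. Cohen, B. Mann and R. J. Milgram, *The topology of rational functions and divisors of surfaces*, Acta Math. 166 (1991).

[CGL] X. Chen, F. Gounelas and C. Liedtke, *Curves on K3 surfaces*, Duke Math. J. 171 (2022).

[Ch] L. Cherveny, *Genus-zero mirror principle for two marked points*, arXiv preprint (2010).

[Che] W. Chen, *Stability in the cohomology of the space of complex irreducible polynomials in several variables*, arXiv:1902.01882.

[Cl] H. Clemens, *Homological equivalence, modulo algebraic equivalence, is not finitely generated*, Publ. Math. IHÉS 58 (1983).

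[DM] O. Debarre and L. Manivel, *Sur la variété des espaces linéaires contenus dans une intersection complète*, Math. Ann. 312 (1998); preprint version *Schémas de Fano*, alg-geom/9611033.

[FP] W. Fulton and R. Pandharipande, *Notes on stable maps and quantum cohomology*, Proc. Sympos. Pure Math. 62, Part 2 (1997).

[Fu] K. Furukawa, *Rational curves on hypersurfaces*, J. Reine Angew. Math. 665 (2012).

[FW] B. Farb and J. Wolfson, *Topology and arithmetic of resultants, I: spaces of rational maps*, arXiv:1506.02713.

[Gi] A. Givental, *Equivariant Gromov–Witten invariants*, Internat. Math. Res. Notices (1996).

[Ka] S. Katz, *On the finiteness of rational curves on quintic threefolds*, Compositio Math. 60 (1986).

[KiP] B. Kim and R. Pandharipande, *The connectedness of the moduli space of maps to homogeneous spaces*, in Symplectic Geometry and Mirror Symmetry, World Scientific (2001).

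[KlP] A. Klemm and R. Pandharipande, *Enumerative geometry of Calabi–Yau 4-folds*, Comm. Math. Phys. 281 (2008).

[LLY] B. Lian, K. Liu and S.-T. Yau, *Mirror principle I*, Asian J. Math. 1 (1997).

[Ra] Z. Ran, *Regular and rigid curves on some Calabi–Yau and general-type complete intersections*, arXiv:2207.01096.

[Se] G. Segal, *The topology of spaces of rational functions*, Acta Math. 143 (1979).

[Th] J. F. Thomsen, *Irreducibility of $\overline M_{0,n}(G/P,\beta)$*, Internat. J. Math. 9 (1998).

[TZ] Z. Tian and H. R. Zong, *One-cycles on rationally connected varieties*, Compositio Math. 150 (2014); arXiv:1209.4342.

[Z1] A. Zinger, *Genus-zero two-point hyperplane integrals in the Gromov–Witten theory*, Comm. Anal. Geom. 17 (2009).

[Z2] A. Zinger, *The genus 0 Gromov–Witten invariants of projective complete intersections*, Geom. Topol. 18 (2014).
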